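# MARKOV TYPE OF CAT(0) CUBE COMPLEXES

Claude

*Autonomous unpublished manuscript*

We determine how fast a stationary reversible Markov chain can spread in a CAT(0) cube complex. In dimension $D$, the largest Markov type 2 constant is of order $\sqrt{1+\log D}$ for the CAT(0) metric and of order $\sqrt D$ for the combinatorial metric. When the dimension is unbounded, a locally finite complex can fail to have any nontrivial Markov type, and Lipschitz maps from its subsets into Hilbert space need not extend. The upper bounds combine time reversal with a martingale inequality, one hyperplane at a time.

**1. Introduction and preliminaries.** This paper determines, up to absolute constants, how the Markov type 2 constant of CAT(0) cube complexes depends on their dimension. The case of dimension one is the theorem of Naor, Peres, Schramm and Sheffield [18] on trees. The case of unbounded dimension gives a negative answer, within the class of cube complexes, to their question whether nonpositive curvature implies Markov type 2.

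We describe the results first and give the definitions concerning cube complexes afterwards. Following Ball [3], let $M_p(X,d)$ be the least $M\in[0,\infty]$ such that

$$(1.1)\qquad \mathbb E\,d(f(Z_0),f(Z_t))^p\le M^p\,t\;\mathbb E\,d(f(Z_0),f(Z_1))^p$$

for every stationary reversible Markov chain $Z$ on a finite set $E$, every $f:E\to X$ and every integer $t\ge1$. The space has *Markov type* $p$ if $M_p<\infty$. Every metric space has Markov type 1, and $M_2=1$ for Hilbert space [3].

A CAT(0) cube complex carries its piecewise Euclidean length metric $d$, and its vertex set carries the graph metric $d_1$. With suprema over all such complexes of dimension at most $D\ge1$, we prove

$$(1.2)\qquad \tfrac1{12}\sqrt{1+\log D}\le\sup_X M_2(X,d)\le 31\sqrt{1+\log D}$$

and

$$(1.3)\qquad \tfrac13\sqrt D\le\sup_X M_2(X,d_1)\le31\sqrt D .$$

The upper bounds require neither local finiteness nor a group action.

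EXAMPLE 1.1. Let $X$ be a product of $D$ trees. The square of $d$ is additive over the factors, so by [18] the constant $M_2(X,d)$ is bounded independently of $D$. Products therefore do not account for the growth in (1.2). By contrast, the order of growth in (1.3) is attained by a single cube.

The theorem on trees was proved in [18] by means of the forward–backward martingale decomposition of Lyons and Zheng [16]. It covers complexes that embed in a product of $k$ trees, with a constant depending on $k$, but Chepoi and Hagen [6] showed that a finite-dimensional complex need not embed isometrically in any finite product of trees. Ding, Lee and Peres [7] proved Markov type 2 for spaces of finite Assouad–Nagata dimension, and Wright [19] bounded the asymptotic dimension of a cube complex by its dimension. We know of no earlier estimate of $M_2$ in terms of $D$ alone.

The upper bounds are proved in Section 2. We give each hyperplane a weight, namely a conditional probability that a killed walk fails to cross it. Along nested hyperplanes these weights are bounded by a telescoping sum, while time reversal bounds the sum of their reciprocals by the energy of the chain. The dimension enters only through the number of hyperplanes that can be pairwise non-nested.

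In the other direction, Gromov [10] and Kondo [13] constructed CAT(0) spaces without nontrivial Markov type. These spaces contain expanders, which is impossible in cube complexes because their Izeki–Nayatani invariant is at most $1/2$ (Fujiwara and Toyoda [9]). In Section 3 we map finite 3-regular graphs into cube complexes so that large tree-like balls are embedded almost isometrically, up to scale. This suffices for the lower bound in (1.2). Section 4 treats the extension of Lipschitz maps. There we prove an upper bound of order $\sqrt{1+\log D}$ and show that no dimension-free bound exists, but we do not determine the exact order.

We now fix the setting. Let $P$ be a finite partially ordered set with a symmetric irreflexive relation $\#$ such that $h\,\#\,k$ and $k\le k'$ imply $h\,\#\,k'$. Let $X(P)$ be the set of $x\in[0,1]^P$ satisfying

$$(1.4)\qquad x_h=1\ \text{ if } h<k \text{ and } x_k>0,\qquad\qquad x_hx_k=0\ \text{ if } h\,\#\,k.$$

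This is a union of faces of $[0,1]^P$, and we give it the length metric $d$ induced by the Euclidean norm. We use three standard facts.

(A) Each $X(P)$ is a CAT(0) cube complex, and every finite CAT(0) cube complex is isomorphic to some $X(P)$; see [1], and also [4]. The elements of $P$ correspond to the hyperplanes.

(B) Every finite subset of a CAT(0) cube complex lies in a finite subcomplex that is convex for both $d$ and $d_1$; see [11], Section 2.

(C) A geodesic in a finite cube complex consists of finitely many straight segments; see [5], Chapter I.7.

An *ideal* is a downward closed subset of $P$ containing no pair $h\,\#\,k$. The vertices of $X(P)$ are the indicators of ideals, and we identify an ideal with its indicator. Thus $d(I,J)\le d_1(I,J)=|I\triangle J|$. If $A$ is a set of maximal elements of an ideal $I$, then letting the coordinates in $A$ vary freely produces a cube of $X(P)$, and every cube arises in this way. Consequently the dimension of $X(P)$ is the largest size of an antichain contained in an ideal.

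**Notation and conventions.** In a partially ordered set, a *chain* is a totally ordered subset and an *antichain* is a set of pairwise incomparable elements. We write $\mathbb E[\xi;A]$ for $\mathbb E[\xi\mathbb 1_A]$. Logarithms are natural. States of stationary probability zero are always discarded. For random walks on networks we refer to [15].

**2. Upper bounds by time reversal.** It is enough to prove the upper bounds when $X=X(P)$ and $f$ takes values in the vertices. Indeed, (A) and (B) reduce the problem to $X(P)$. For the metric $d$, regular subdivision of the cubes followed by rescaling gives another CAT(0) cube complex of the same dimension. The vertices of these subdivisions are dense, and both sides of (1.1) are continuous in $f$. We assume this reduction throughout the section, and write $I_i$ for the ideal $f(i)$.

LEMMA 2.1. *Let $J\subset I$ be ideals, and give each $h\in I\setminus J$ a weight $\theta_h>0$. If every chain in $I\setminus J$ has total weight at most $K$, then*

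$$d(I,J)^2\le K\sum_{h\in I\setminus J}\frac1{\theta_h}.$$

PROOF. Let $a_h$ be the largest weight of a chain in $I\setminus J$ lying strictly below $h$, the empty chain included. Then $a_h+\theta_h\le K$, and $a_h+\theta_h\le a_k$ whenever $h<k$. For $0\le s\le K$, let $\gamma(s)$ have coordinates $1$ on $J$, coordinates $0$ outside $I$, and

$$\gamma_h(s):=\min\{1,(s-a_h)^+/\theta_h\},\qquad h\in I\setminus J.$$

This point satisfies (1.4), so $\gamma$ is a path in $X$ from $J$ to $I$. The square of its length is at most $K\int_0^K|\gamma'(s)|^2ds=K\sum_h1/\theta_h$. $\square$

Fix a stationary reversible chain $Z$ on $E$, with transition matrix $(p_{ij})$ and stationary law $\pi$, and fix an integer $t\ge1$. Put

$$\sigma^2:=\mathbb E\,d(f(Z_0),f(Z_1))^2 .$$

We replace $Z$ by a walk that follows geodesics. For each unordered pair $i\ne j$ with $p_{ij}>0$, let $\gamma:[0,1]\to X$ be the constant speed geodesic from $I_i$ to $I_j$. Choose $0=s_0<\dots<s_r=1$ so that $\gamma$ is affine on each $[s_{l-1},s_l]$. Join $i$ to $j$ by a path with $r$ edges and $r-1$ new vertices, and give its $l$th edge the conductance $\pi_ip_{ij}/(s_l-s_{l-1})$.

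Let $V\supset E$ be the resulting vertex set. Extend $f$ to $F:V\to X$ by sending the successive vertices of each such path to the points $\gamma(s_l)$. Write $c(z,z')$ for the conductances, and set

$$\mathcal E(g):=\sum_{\{z,z'\}\subset V}c(z,z')\,(g(z)-g(z'))^2 .$$

The coordinates $F_h$ of $F$ satisfy

$$(2.1)\qquad \sum_{h\in P}\mathcal E(F_h)=\sum_{\{i,j\}}\pi_ip_{ij}\,d(I_i,I_j)^2=\tfrac12\sigma^2 .$$

Now adjoin a vertex $\partial$, joined to each $i\in E$ with conductance $\pi_i/t$. Let $c(z)$ be the total conductance at $z$, including any edge to $\partial$. Let $Y$ be the walk with transition probabilities $q(z,z'):=c(z,z')/c(z)$, stopped at the time $\zeta$ at which it reaches $\partial$. Its laws are denoted by $\mathbb P_z$, and $\mathbb P_\pi:=\sum_i\pi_i\mathbb P_i$.

For $j\in E$, the function $g(z):=\mathbb P_z(Y_{\zeta-1}=j)$ is harmonic at the new vertices, hence affine in $s_l$ along each inserted path. Its equation at $i\in E$ is therefore

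$$g(i)+t\sum_kp_{ik}\,(g(i)-g(k))=\mathbb 1_{\{i=j\}}.$$

Solving by a geometric series shows that, under $\mathbb P_\pi$,

$$(2.2)\qquad (Y_0,Y_{\zeta-1})\ \text{ has the law of }\ (Z_0,Z_N),\qquad \mathbb P(N=s)=\frac{t^s}{(t+1)^{s+1}},\quad s\ge0,$$

where $N$ is independent of $Z$. In particular, the law of this pair is symmetric.

For $h\in P$ define

$$A_h:=\{z\in V:F_h(z)=0\},\qquad B_h:=\{z\in V:F_h(z)=1\}.$$

Let $T_h:=\inf\{m\ge0:Y_m\in A_h\}$ and $u_h(z):=\mathbb P_z(T_h=\infty)$, so that $u_h(\partial)=1$. On the event $\{Y_0\in B_h,\ T_h<\infty\}$, let $W_h$ be the last vertex of $B_h$ visited before $T_h$. The next lemma is a weighted form of the classical last-exit formula for capacity.

LEMMA 2.2. *Almost surely $u_h(W_h)>0$ on this event, and*

$$\mathbb E_\pi\Big[\frac1{u_h(W_h)};\ Y_0\in B_h,\ T_h<\infty\Big]\le t\,\mathcal E(F_h).$$

PROOF. Let $z_0,\dots,z_m$ be a path in $V\setminus A_h$ with $z_0\in E$. Since $\pi_{z_0}=t\,c(z_0)\,q(z_0,\partial)$, reversing the path gives

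$$\pi_{z_0}\prod_{l<m}q(z_l,z_{l+1})=t\,c(z_m)\Big(\prod_{l<m}q(z_{l+1},z_l)\Big)q(z_0,\partial).$$

Summing over all such paths that end at $z$, we obtain

$$(2.3)\qquad \sum_{m\ge0}\mathbb P_\pi(Y_m=z,\ m<T_h)=t\,c(z)\,u_h(z).$$

Let $v(z')$ be the probability that the walk on the network *without* $\partial$, started at $z'$, reaches $A_h$ before $B_h$. Adjoining $\partial$ only decreases the transition probabilities within $V$. Hence $v(z')$ is at least the probability that $Y$, started at $z'$, reaches $A_h$ before $B_h\cup\{\partial\}$. By (2.3) and the Markov property, for $z\in B_h$,

$$\mathbb P_\pi(Y_0\in B_h,\ T_h<\infty,\ W_h=z)\le t\,u_h(z)\sum_{z'\in V}c(z,z')\,v(z').$$

This proves the first assertion, and bounds the expectation by $t\sum_{z\in B_h}\sum_{z'\in V}c(z,z')v(z')$.

The function $v$ equals $1$ on $A_h$, vanishes on $B_h$, and is harmonic for $\mathcal E$ elsewhere. By Green's formula the last double sum equals $\mathcal E(v)$. Since $1-F_h$ has the same values on $A_h\cup B_h$, Dirichlet's principle gives $\mathcal E(v)\le\mathcal E(F_h)$. $\square$

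Fix a starting state $i\in E$. If $h<k$ both belong to $I_i$, then, $\mathbb P_i$-a.s.,

$$(2.4)\qquad Y_m\in B_h\qquad\text{whenever } m\le T_k\text{ and } m<\zeta.$$

For $m<T_k$ this follows from (1.4). For $m=T_k$, note that $m\ge1$ and that the segment from $F(Y_{m-1})$ to $F(Y_m)$ lies in $X$. Its $k$th coordinate is positive except at the final point, so its $h$th coordinate is identically $1$. In particular, $T_h<\infty$ implies $T_k<T_h$.

For $h\in I_i$ put

$$\rho_h:=\mathbb P_i(T_h<\infty),\qquad \rho_h^+:=\min\{\rho_k:k\in I_i,\ k>h\},$$

where the minimum of the empty set is $1$. Let $Q_i:=\{h\in I_i:\rho_h>0\}$, and define

$$\tau_h:=1-\rho_h/\rho_h^+,\qquad h\in Q_i .$$

All of these numbers depend on $i$.

LEMMA 2.3. *We have $\tau_h>0$ for $h\in Q_i$, and*

$$(2.5)\qquad \sum_{i\in E}\pi_i\sum_{h\in Q_i}\frac{\rho_h}{\tau_h}\le\frac32\,t\sigma^2 .$$

PROOF. Fix $i$ and $h\in Q_i$. Let $T^+:=T_k$ for an element $k$ attaining the minimum in $\rho_h^+$, and let $T^+:=0$ if $h$ is maximal in $I_i$. By (2.4), on $\{T^+<\infty\}$ we have $Y_{T^+}\in B_h$ and $T^+<T_h$, and this event contains $\{T_h<\infty\}$. The strong Markov property gives

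$$\delta:=\rho_h^+-\rho_h=\mathbb E_i[u_h(Y_{T^+});\ T^+<\infty].$$

The process $u_h(Y_{m\wedge T_h})$ is a nonnegative martingale, and $W_h$ is visited between the times $T^+$ and $T_h$. Doob's maximal inequality, applied from time $T^+$ onward, yields

$$\mathbb P_i\big(T_h<\infty,\ u_h(W_h)\ge1/s\big)\le\delta s,\qquad s>0 .$$

Since $\rho_h>0$ and $u_h(W_h)>0$, it follows that $\delta>0$, and so $\tau_h>0$. Moreover,

$$\mathbb E_i\Big[\frac1{u_h(W_h)};\ T_h<\infty\Big]\ge\int_0^\infty(\rho_h-\delta s)^+\,ds=\frac{\rho_h^2}{2\delta}.$$

The same expectation is at least $\rho_h$, because $u_h\le1$. Therefore

$$\frac{\rho_h}{\tau_h}=\rho_h+\frac{\rho_h^2}{\delta}\le3\,\mathbb E_i\Big[\frac1{u_h(W_h)};\ T_h<\infty\Big].$$

Now $h\in I_i$ if and only if $i\in B_h$. Multiply by $\pi_i$, sum over $i$ and $h$, and use Lemma 2.2 and (2.1). $\square$

So far the dimension has played no part. Keeping $i$ fixed, take any $Q\subset Q_i$, and for integers $j\ge0$ define

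$$L_j:=\{h\in Q:e^{-j-1}<\rho_h\le e^{-j}\},\qquad S_j:=\sum_{h\in L_j}\frac{\mathbb 1_{\{T_h<\infty\}}}{\tau_h}.$$

LEMMA 2.4. (a) *Every chain $C\subset L_j$ satisfies $\sum_{h\in C}\tau_h\le2$.*

(b) *If every antichain in $Q$ has at most $w\ge1$ elements, then*

$$\mathbb E_i\Big[\Big(\sum_j\sqrt{S_j}\Big)^2\Big]\le(7+2\log w)\sum_{h\in Q}\frac{\rho_h}{\tau_h}.$$

PROOF. (a) Write the chain as $h_1<\dots<h_m$. For $l<m$,

$$\tau_{h_l}\le1-\rho_{h_l}/\rho_{h_{l+1}}\le\log(\rho_{h_{l+1}}/\rho_{h_l}).$$

These terms sum to at most $1$, and $\tau_{h_m}\le1$.

(b) Let $b_j:=\mathbb E_iS_j=\sum_{h\in L_j}\rho_h/\tau_h$. By the definition of $L_j$, we always have $S_j\le e^{j+1}b_j$. If $S_k>0$, then (2.4) shows that $T_h<\infty$ for some maximal element $h$ of $L_k$. There are at most $w$ such elements, so $\mathbb P_i(S_k>0)\le we^{-k}$. Hence, for $j\le k$,

$$\mathbb E_i\sqrt{S_jS_k}\le(e^{j+1}b_j)^{1/2}\,(we^{-k}b_k)^{1/2}.$$

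The Cauchy–Schwarz inequality also bounds the left side by $\sqrt{b_jb_k}$. Thus, for all $j$ and $k$,

$$\mathbb E_i\sqrt{S_jS_k}\le\kappa(|j-k|)\,\frac{b_j+b_k}2,\qquad \kappa(x):=\min\{1,\sqrt{ew}\,e^{-x/2}\}.$$

To finish, sum over $j$ and $k$, and observe that

$$\sum_{m\in\mathbb Z}\kappa(|m|)\le1+2\int_0^\infty\kappa(x)\,dx=7+2\log w.\qquad\square$$

THEOREM 2.5. *Every CAT(0) cube complex $X$ of dimension at most $D$ satisfies*

$$M_2(X,d)\le31\sqrt{1+\log D}\qquad\text{and}\qquad M_2(X,d_1)\le31\sqrt D .$$

PROOF. Let $I:=I_{Y_0}$ and $J:=I_{Y_{\zeta-1}}$. Under $\mathbb P_i$, every $h\in I\setminus J$ has $T_h<\infty$, and so almost surely belongs to $Q_i$.

For the metric $d$, take $Q=Q_i$ and give $h\in(I\setminus J)\cap L_j$ the weight $\theta_h:=\sqrt{S_j}\,\tau_h>0$. By Lemma 2.4(a), each chain in $I\setminus J$ has weight at most $2\sum_j\sqrt{S_j}$. Also $\sum_{h\in I\setminus J}1/\theta_h\le\sum_j\sqrt{S_j}$. Lemma 2.1 gives

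$$d(I,I\cap J)^2\le2\Big(\sum_j\sqrt{S_j}\Big)^2 .$$

Antichains in $I_i$ have at most $D$ elements, so Lemma 2.4(b) and (2.5) imply

$$\mathbb E_\pi\,d(I,I\cap J)^2\le3(7+2\log D)\,t\sigma^2\le21(1+\log D)\,t\sigma^2 .$$

The pair $(I,J)$ has a symmetric law. By (2.2) and the triangle inequality through $I\cap J$,

$$(2.6)\qquad \mathbb E\,d(f(Z_0),f(Z_N))^2\le84(1+\log D)\,t\sigma^2 .$$

For the metric $d_1$, use Dilworth's theorem to partition $Q_i$ into at most $D$ chains, and let $Q$ be one of them. Lemma 2.4(a) and the Cauchy–Schwarz inequality give $|(I\setminus J)\cap L_j|\le\sqrt{2S_j}$. By Lemma 2.4(b) with $w=1$,

$$\mathbb E_i|(I\setminus J)\cap Q|^2\le14\sum_{h\in Q}\frac{\rho_h}{\tau_h}.$$

Applying Cauchy–Schwarz to the sum over the chains, and then (2.5), we get $\mathbb E_\pi|I\setminus J|^2\le21Dt\sigma^2$. By symmetry,

$$(2.7)\qquad \mathbb E\,d_1(f(Z_0),f(Z_N))^2\le84D\,t\sigma^2\le84D\,t\;\mathbb E\,d_1(f(Z_0),f(Z_1))^2 .$$

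It remains to replace $N$ by $t$. For either metric, let $\Delta(s)$ be the mean square distance between $f(Z_0)$ and $f(Z_s)$. Stationarity gives $\Delta(t)\le2\Delta(s)+2\Delta(t-s)$ for $0\le s\le t$. In this range $\mathbb P(N=s)\ge1/(e(t+1))$. Consequently

$$\Delta(t)\le\frac4{t+1}\sum_{s=0}^t\Delta(s)\le4e\,\mathbb E\,\Delta(N).$$

The theorem follows from (2.6) and (2.7), since $336e<31^2$. $\square$

**3. A chain with linear speed.** Random walk on a 3-regular graph of large girth has linear speed for a long time. Linial, Magen and Naor [14] used this to obstruct embeddings into spaces of Markov type 2. We reproduce this behavior inside a cube complex. The moves split and join binary blocks, as in the cube complexes associated with Thompson's groups [8].

LEMMA 3.1. *Let $I$ and $J$ be ideals. Suppose that $C_1,\dots,C_r$ are disjoint chains with $m$ elements, each contained in $I\setminus J$ or in $J\setminus I$. Then $d(I,J)\ge m\sqrt r$.*

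PROOF. Define $\Phi:X(P)\to\mathbb R^r$ by $\Phi_l(x):=\sum_{h\in C_l}x_h$. On any cube, at most one coordinate from each chain varies. Since the chains are disjoint, $\Phi$ is 1-Lipschitz on each cube, and hence for $d$. Finally, $|\Phi(I)-\Phi(J)|=m\sqrt r$. $\square$

Fix $n\ge1$ and an alphabet with $3(2^{n+1}-1)$ letters. A *block of level $j$* is a word of $2^j$ distinct letters. Let $P_n$ be the set of blocks of levels $1,\dots,n$. Write $h\le k$ if $h$ is obtained from $k$ by passing to the first or second half zero or more times. Write $h\,\#\,k$ if $h$ and $k$ are incomparable and share a letter.

Two blocks below a common block are either comparable or have no common letter. It follows that $h\,\#\,k$ and $k\le k'$ imply $h\,\#\,k'$. Thus $X_n:=X(P_n)$ is a CAT(0) cube complex. An antichain in an ideal consists of blocks with pairwise disjoint sets of letters, so

$$(3.1)\qquad \dim X_n<3\cdot2^n .$$

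Let $\Omega$ be the set of arrays $\omega=(\omega(j,a):0\le j\le n,\ a\in\mathbb Z/3\mathbb Z)$ in which $\omega(j,a)$ is a block of level $j$ and every letter occurs exactly once. Let $I(\omega)$ be the ideal of all elements of $P_n$ that lie below or equal an entry of $\omega$.

For $a\in\mathbb Z/3\mathbb Z$, define $s_a:\Omega\to\Omega$ by making the exchanges

$$(3.2)\qquad \omega(j+1,a)\ \longleftrightarrow\ \omega(j,a+1)\,\omega(j,a+2),\qquad 0\le j<n .$$

In other words, the concatenation on the right is placed in position $(j+1,a)$, and the two halves of the word on the left are placed, in order, in positions $(j,a+1)$ and $(j,a+2)$. The three remaining entries are unchanged. The $n$ exchanges involve disjoint sets of positions, so $s_a$ is an involution.

LEMMA 3.2. *Let $1\le m\le n$, and let $a_1,\dots,a_m$ satisfy $a_k\ne a_{k+1}$ for $k<m$. Given $\omega_0\in\Omega$, put $\omega_k:=s_{a_k}\omega_{k-1}$. Then*

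$$(3.3)\qquad m\sqrt{2(n-m+1)}\le d(I(\omega_0),I(\omega_m))\le m\sqrt{2n}.$$

PROOF. Passing from $I(\omega)$ to $I(s_a\omega)$ removes the blocks $\omega(j,a)$ and adds the blocks $(s_a\omega)(j,a)$, for $1\le j\le n$. These $2n$ blocks and the three unchanged entries have pairwise disjoint sets of letters. Therefore $I(\omega)\cup I(s_a\omega)$ is an ideal in which all $2n$ blocks are maximal. The two vertices are then opposite corners of a cube of dimension $2n$, which proves the upper bound.

For $0\le j\le n-m$ consider

$$C_j:=\{\omega_k(j+k,a_k):1\le k\le m\}.$$

Because $a_k\ne a_{k+1}$, rule (3.2) makes $\omega_k(j+k,a_k)$ one of the halves of $\omega_{k+1}(j+k+1,a_{k+1})$. Hence $C_j$ is a chain with $m$ elements. Its largest element is the entry $\omega_m(j+m,a_m)$. So $C_j\subset I(\omega_m)$, and the chains for different $j$ are disjoint.

The smallest element of $C_j$ is the concatenation of two different entries of $\omega_0$, and so is not in $I(\omega_0)$. Since ideals are downward closed, no element of $C_j$ is in $I(\omega_0)$. We have found $n-m+1$ disjoint chains in $I(\omega_m)\setminus I(\omega_0)$. The reversed sequence gives as many in $I(\omega_0)\setminus I(\omega_m)$. Now apply Lemma 3.1. $\square$

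THEOREM 3.3. (a) *For every $p>1$,*

$$M_p(X_n,d)\ge\frac{(n/2)^{1-1/p}}{3\sqrt2}.$$

(b) *The estimates (1.2) and (1.3) hold for every $D\ge1$.*

PROOF. (a) Let $Z_0$ be uniform on $\Omega$, and at each step apply one of the three involutions, chosen independently and uniformly. This chain is stationary and reversible. Let $\ell_t$ be the length of the sequence of the first $t$ choices after repeatedly cancelling equal neighbors. At each step this length changes by one, and it increases with conditional probability at least $2/3$. Thus

$$(3.4)\qquad \ell_t\le t\qquad\text{and}\qquad\mathbb E\,\ell_t\ge t/3 .$$

Take $t:=\lceil n/2\rceil$. By (3.3), $d(I(Z_0),I(Z_t))\ge\ell_t\sqrt n$, while a single step has length at most $\sqrt{2n}$. Jensen's inequality and (1.1) give

$$(t/3)^p\,n^{p/2}\le M_p(X_n,d)^p\;t\,(2n)^{p/2},$$

which proves (a).

(b) The upper bounds are Theorem 2.5. Any space with at least two points has $M_2\ge1$. This gives the lower bound in (1.2) for $D<6$, and in (1.3) for $D=1$.

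For $D\ge6$ choose $n\ge1$ with $3\cdot2^n\le D<6\cdot2^n$. Then $\dim X_n\le D$ by (3.1), and $1+\log D\le4n$. By (a),

$$M_2(X_n,d)\ge\tfrac16\sqrt n\ge\tfrac1{12}\sqrt{1+\log D}.$$

For (1.3) with $D\ge2$, run simple random walk on $\{0,1\}^D$ for $D$ steps. Its expected $d_1$-displacement is $\frac D2(1-(1-2/D)^D)\ge D/3$, so $M_2\ge\sqrt D/3$. $\square$

COROLLARY 3.4. *There is a locally finite CAT(0) cube complex $X$ such that $M_p(X,d)=\infty$ for every $p>1$.*

PROOF. For each $n$, attach $X_n$ by one of its vertices to the $n$th vertex of a ray. The result is a locally finite CAT(0) cube complex containing every $X_n$ isometrically. $\square$

**4. Extension of Lipschitz maps.** Let $\operatorname{ext}(X)$ be the infimum of the numbers $L$ such that every 1-Lipschitz map from a subset of $X$ into a Hilbert space has an $L$-Lipschitz extension to $X$. Ball's extension theorem [3] states that $\operatorname{ext}(X)\le C\,M_2(X)$ for every metric space $X$, where $C$ is an absolute constant. In this section cube complexes carry the metric $d$.

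THEOREM 4.1. (a) *Every CAT(0) cube complex $X$ of dimension at most $D$ satisfies $\operatorname{ext}(X)\le31C\sqrt{1+\log D}$.*

(b) *There are a locally finite CAT(0) cube complex $X$ and a Lipschitz map from a subset of $X$ into $\ell_2$ that has no Lipschitz extension to $X$.*

PROOF. Part (a) follows from Ball's theorem and Theorem 2.5. For (b), we combine Lemma 3.2 with the mod 2 homology covers used in [2] and with the familiar device of prescribing a map on a separated copy of a graph (compare [12]).

Fix an integer $b\ge1$, and set

$$m:=2b^2,\qquad n:=m^3,\qquad\lambda:=\sqrt{2n}=4b^3 .$$

By (3.3), the graph on $\Omega$ with edges $\{\omega,s_a\omega\}$ is 3-regular and has girth greater than $n$. Let $\Sigma$ be its edge set. Extend each $s_a$ to an involution on pairs $(\omega,U)$, with $U\subset\Sigma$, by

$$s_a(\omega,U):=\big(s_a\omega,\ U\triangle\{\{\omega,s_a\omega\}\}\big).$$

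Let $\Gamma$ be one orbit of the group that these involutions generate. Map $\Gamma$ into the CAT(0) cube complex $X_n\times[0,\lambda]^\Sigma$ by $\varphi(\omega,U):=(I(\omega),\lambda\mathbb 1_U)$. We measure distances by $d':=d/\lambda$. One step in $\Gamma$ moves $\varphi$ by at most $\sqrt2$.

For $x=(\omega,U)$ and $y=(\omega',U')$ in $\Gamma$, put $\delta(x,y):=|U\triangle U'|$. The edge set $U\triangle U'$ has odd degree exactly at $\omega$ and $\omega'$, and nowhere if $\omega=\omega'$. If $\delta(x,y)\le n$, this set contains no cycle, so it is a path of length $\delta(x,y)$ from $\omega$ to $\omega'$. Using (3.3) when $\delta(x,y)\le n/2$, and the second factor otherwise, we find

$$(4.1)\qquad d'(\varphi(x),\varphi(y))\ge\min\{\delta(x,y),\sqrt n\}/\sqrt2 .$$

At each $\varphi(x)$ attach a segment of $d'$-length $m$, and call its free end $x^*$. This produces a finite CAT(0) cube complex $X'_b$. The kernel $\exp(-\delta/m^2)$ is a Gaussian kernel in the vectors $\mathbb 1_U$, and is therefore positive definite. Hence there are vectors $g(x^*)\in\ell_2$ with

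$$\|g(x^*)-g(y^*)\|^2=n\big(1-e^{-\delta(x,y)/m^2}\big).$$

For $x\ne y$, (4.1) gives

$$\|g(x^*)-g(y^*)\|\le\min\{\sqrt{m\,\delta(x,y)},\sqrt n\}\le m+\min\{\delta(x,y),\sqrt n\}\le\sqrt2\,d'(x^*,y^*).$$

Thus $g$ is $\sqrt2$-Lipschitz for $d'$.

Suppose that $\bar g:X'_b\to\ell_2$ extends $g$ and is $L$-Lipschitz for $d'$. Run the stationary walk $Z$ on $\Gamma$ for $t:=m^2\le n$ steps. The reduced path has no repeated edge, so $\delta(Z_0,Z_t)=\ell_t$. By (3.4) and the inequality $1-e^{-r}\ge(1-e^{-1})r$ on $[0,1]$,

$$\mathbb E\,\|g(Z_t^*)-g(Z_0^*)\|^2\ge n/5 .$$

On the other hand, $\|g(x^*)-\bar g(\varphi(x))\|\le Lm$ for every $x$. Since $M_2(\ell_2)=1$, we also have

$$\mathbb E\,\|\bar g(\varphi(Z_t))-\bar g(\varphi(Z_0))\|^2\le2L^2m^2 .$$

Minkowski's inequality now gives $\sqrt{n/5}\le(2+\sqrt2)Lm$, so $L\ge\sqrt m/8$. Returning to the metric $d$, the map $g_b:=\lambda g/\sqrt2$ is 1-Lipschitz, and each of its extensions to $X_b'$ has Lipschitz constant at least $b/8$.

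Finally, attach the complexes $X'_b$ to vertices of a ray, so far apart that the distance between $X'_b$ and $X'_{b'}$ exceeds $\max\|g_b\|+\max\|g_{b'}\|$ whenever $b\ne b'$. The union of the maps $g_b$ is then 1-Lipschitz and has no Lipschitz extension. $\square$

REMARK 4.2. Mendel and Naor [17] extended Ball's theorem to targets that are complete CAT(0) spaces, for extension to finitely many additional points. By Theorem 2.5, the bound $O(\sqrt{1+\log D})$ holds in that setting as well.
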